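\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{assertion*}{Assertion}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The Evans--Krylov theorem in polyhedra]{The Evans--Krylov theorem in non-obtuse polyhedra and the sharp condition for $C^{2,\alpha}$ Neumann regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a compact Riemannian polyhedron $M$ of any dimension, we compare three assertions.

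\noindent $\mathbf{(G)}$: Each edge is everywhere acute or everywhere right-angled, and the twisting of the faces satisfies an explicit cocycle condition.

\noindent $\mathbf{(R)}$: Viscosity solutions of the Neumann problem, for every concave or convex uniformly elliptic equation with H\"older coefficients, are $C^{2,\alpha}$ up to all edges and corners.

\noindent $\mathbf{(H)}$: Local Neumann harmonic functions are $C^{2,\alpha}$.

We show that the three are equivalent. In particular the Evans--Krylov theorem holds in every non-obtuse Euclidean polyhedron, with no symmetry assumption on the operator. For the Laplacian this is a recent theorem of Edelen and Li. At the vertices of such a polyhedron we obtain a second order expansion even without concavity. For curved faces, non-obtuse angles are equivalent to $C^{1,\beta}$ regularity for all $\beta<1$, but even strictly acute angles do not give $C^2$ regularity.
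\end{abstract}

\maketitle

\section{Introduction}

This article determines when solutions of the Neumann problem have H\"older continuous second derivatives at edges and corners, for linear and fully nonlinear equations alike. The question arises in the minimal surface approach \cite{Li} to Gromov's polyhedral comparison theorems \cite{Gr}, where curvature must be controlled up to the corners. It also arises for the Bellman equations of controlled reflected diffusions. We first fix the domains and the equations.

\begin{definition}
A \emph{Riemannian polyhedron} $(M^n,g)$, $n\ge2$, is a smooth manifold with corners with a smooth metric. Near a point we denote the faces by $\Gamma_1,\dots,\Gamma_k$ and their \emph{inward} unit normals by $\nu_1,\dots,\nu_k$. On the edge $\Gamma_i\cap\Gamma_j$, the \emph{dihedral angle} $\theta_{ij}\in(0,\pi)$ and the \emph{twist} $\tau_{ij}$ are given by
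\[
\cos\theta_{ij}=-\langle\nu_i,\nu_j\rangle,\qquad
\tau_{ij}(X)=\langle\nabla_X\nu_i,\nu_j\rangle-\langle\nabla_X\nu_j,\nu_i\rangle,
\]
where $X$ is tangent to the edge. We call $M$ \emph{non-obtuse} if $\theta_{ij}\le\pi/2$ everywhere.
\end{definition}

The normals of a non-obtuse polyhedral cone with nonempty interior are linearly independent. So every non-obtuse convex polyhedron is a manifold with corners.

Fix $0<\lambda\le\Lambda$, and let $\cM^+(B)=\Lambda\tr B^+-\lambda\tr B^-$ and $\cM^-(B)=-\cM^+(-B)$ be the Pucci operators. A function $F$ of symmetric matrices is \emph{uniformly elliptic} if
\[
\cM^-(B-B')\le F(B)-F(B')\le \cM^+(B-B').
\]
We study the problem written in coordinates as
\begin{equation}\label{eq:main}
F(D^2u,Du,u,x)=0\ \text{ in the interior},\qquad \partial_{\nu_i}u=0\ \text{ on each }\Gamma_i .
\end{equation}
Here $F(\cdot,\xi,s,x)$ is uniformly elliptic, with eigenvalues taken with respect to $g(x)$, and
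\begin{multline}\label{eq:structure}
|F(B,\xi,s,x)-F(B,\xi',s',x')|\\
\le L(|\xi-\xi'|+|s-s'|)+L|x-x'|^\alpha(1+|B|+|\xi|+|s|).
\end{multline}
We call $F$ concave (convex) if it is so in the variable $B$. This class contains the Laplace--Beltrami operator, linear operators with H\"older coefficients, and Bellman operators.

Solutions are continuous viscosity solutions, as in \cite{CIL,DI}. An upper semicontinuous $u$ is a \emph{subsolution} if $F(D^2\phi(x),D\phi(x),u(x),x)\ge0$ whenever $\phi\in C^2$, the function $u-\phi$ has a local maximum at $x$ relative to $M$, and $\partial_{\nu_i}\phi(x)<0$ for every face through $x$. \emph{Supersolutions} are defined with minima and both inequalities reversed. Throughout, these terms include the boundary condition.

On smooth domains, the $C^{2,\alpha}$ theory of concave equations with Neumann or oblique conditions is well established \cite{LT,MS,LZ}. On domains with corners there are comparison principles \cite{DI}, and in certain nonsmooth domains there are continuity estimates for the gradient \cite{Lb1,Lb2}. We know of no general second derivative estimate for fully nonlinear Neumann problems at corners. For linear equations, Kondrat'ev's method \cite{Ko,Da,MR} reduces the question to an eigenvalue problem on the link of each tangent cone. Edelen and Li \cite{EL} solved that problem for the Laplacian on flat non-obtuse cones and obtained $C^{2,\alpha}$ regularity in all dimensions. Their proof integrates an identity for the traceless Hessian, and relies on the rotational symmetry of the Laplacian.

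A planar computation suggests that the operator should not matter. Consider $a^{ij}D_{ij}u=0$, with constant coefficients, in a wedge $W$ with the Euclidean Neumann condition. Let $W^*$ be the cone spanned by the two inward normals. After a linear change of variables the operator is the Laplacian, and $W,W^*$ have some openings $\omega,\omega^*$. In a complex coordinate $\zeta$ there is then a solution $\operatorname{Re}(c\zeta^\gamma)$ with
\[
\gamma=1+\frac{\omega^*}{\omega}.
\]
If $W$ is non-obtuse then $W\subset W^*$, and if $W$ is obtuse then $W^*\subsetneq W$. Linear maps preserve these inclusions. Hence, \emph{for every} $(a^{ij})$, we have $\gamma\ge2$ exactly when $W$ is non-obtuse. In particular, an obtuse edge produces unbounded second derivatives for every such operator. Our first theorem is the converse, in all dimensions and for nonlinear equations.

\begin{theorem}\label{thm:EK}
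Let $\Omega\subset\R^n$ be a non-obtuse polyhedral cone. There is $\bar\alpha(\Omega,\lambda,\Lambda)\in(0,1)$ with the following property. Let $F$ be uniformly elliptic and concave or convex, with $F(0)=0$, and let $f\in C^\alpha$ with $0<\alpha<\bar\alpha$. Then every bounded solution of the Neumann problem for $F(D^2u)=f$ in $\Omega\cap B_1$ satisfies
\[
|u|_{C^{2,\alpha}(\Omega\cap B_{1/2})}\le C(\Omega,\lambda,\Lambda,\alpha)\big(\|u\|_{L^\infty(\Omega\cap B_1)}+|f|_{C^\alpha(\Omega\cap B_1)}\big).
\]
\end{theorem}

The main step does not use concavity. Write $\Omega=\Omega_0\times Y$, where $Y$ is the largest linear subspace contained in $\Omega$, and write $x=(z,y)$ accordingly.

\begin{theorem}\label{thm:krylov}
Let $\Omega$ be a non-obtuse polyhedral cone, and let $F$ be any uniformly elliptic operator with $F(0)=0$. Let $u$ solve the Neumann problem for $F(D^2u)=0$ in $\Omega\cap B_1$, with $|u|\le1$. Then there are symmetric maps $A(y)$ of $Y^\perp$, scalar on each irreducible factor of $\Omega_0$, such that
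\[
|A|_{C^{\alpha_1}(Y\cap B_{1/2})}\le C,\qquad
|D_zu(z,y)-A(y)z|\le C|z|^{1+\alpha_1}\quad\text{in }\mathring\Omega\cap B_{1/2}.
\]
The constants $C$ and $\alpha_1>0$ depend only on $\Omega,\lambda,\Lambda$.
\end{theorem}

Thus at a vertex, where $Y=\{0\}$, every solution has a second order Taylor expansion. At interior points this can fail \cite{NV}. For the Dirichlet problem on smooth domains, a similar gain at the boundary was found by Silvestre and Sirakov \cite{SS}.

When the faces are curved, the angles no longer decide the matter. For a compact Riemannian polyhedron $M$ we consider the following assertions.

\begin{assertion*}[$G$]
At each $p\in M$, the faces $\Gamma_1,\dots,\Gamma_k$ through $p$ satisfy:
\begin{enumerate}
\item[(G1)] for $i\ne j$, either $\theta_{ij}(p)<\pi/2$, or $\theta_{ij}\equiv\pi/2$ near $p$;
\item[(G2)] for each $X\in T_pM$ tangent to all these faces, there are $h_1,\dots,h_k\in\R$ such that $\tau_{ij}(X)=(h_j-h_i)\cos\theta_{ij}(p)$ for all $i\ne j$.
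\end{enumerate}
\end{assertion*}

\begin{assertion*}[$R$]
For all $\lambda,\Lambda$ there is $\bar\alpha>0$ with the following property. If $F$ is concave or convex and satisfies \eqref{eq:structure} with $0<\alpha<\bar\alpha$, then every solution of \eqref{eq:main} on an open set $O\subset M$ lies in $C^{2,\alpha}_{\rm loc}(O)$.
\end{assertion*}

\begin{assertion*}[$H$]
There is $\alpha\in(0,1)$ such that every weak solution of the Neumann problem for $\Delta_gu=0$ on an open set $O\subset M$ lies in $C^{2,\alpha}_{\rm loc}(O)$.
\end{assertion*}

Open sets are relatively open in $M$, so they may contain edges and corners. The main result is the following.

\begin{theorem}\label{thm:main}
For every compact Riemannian polyhedron,
\[
(G)\Rightarrow(R),\qquad (R)\Rightarrow(H),\qquad (H)\Rightarrow(G).
\]
\end{theorem}

Condition (G2) says that right-angled edges have no twist, and that $\tau_{ij}(X)/\cos\theta_{ij}$ sums to zero around every cycle of acute pairs of faces. Umbilic faces have locally constant angles and no twist. So $(G)$ holds for all non-obtuse Euclidean, spherical and hyperbolic polytopes. It fails for a slightly twisted cube in $\R^3$, and for a slightly twisted regular simplex in $\R^4$. Both are non-obtuse, and both carry local Neumann harmonic functions that are not $C^2$ (Example \ref{ex:twist}). Hence the theorem of \cite{EL} does not extend to all non-obtuse Riemannian polyhedra. What the angle condition alone characterizes is slightly weaker.

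\begin{theorem}\label{thm:C1}
If $M$ is non-obtuse, and $F$ is concave or convex and satisfies \eqref{eq:structure} for some $\alpha>0$, then solutions of \eqref{eq:main} are locally in $C^{1,\beta}\cap W^{2,q}$ for all $\beta<1$ and $q<\infty$. Conversely, if all local Neumann harmonic functions are $C^{1,\beta}$ for all $\beta<1$, then $M$ is non-obtuse.
\end{theorem}

The twisted cube shows that $\beta=1$ cannot be included. We do not characterize the polyhedra with $C^{1,1}$ regularity. The estimates also give classical solutions of Bellman equations.

\begin{cor}\label{cor:exist}
Let $\Omega\subset\R^n$ be a compact non-obtuse polytope, and let $F$ be uniformly elliptic and concave or convex. For small $\alpha>0$ and every $f\in C^\alpha(\Omega)$, the Neumann problem for $F(D^2u)-u=f$ has a unique solution in $C^{2,\alpha}(\Omega)$.
\end{cor}

\subsection{Proof strategies}
Theorem \ref{thm:krylov} is proved with first derivatives only. Each function $U_i=\nu_i\cdot Du$ satisfies Harnack's inequality in the interior and formally vanishes on $\Gamma_i$. On the other faces the $U_i$ are coupled, and this coupling preserves positivity exactly when the angles are non-obtuse. The distances $\ell_i$ to the faces form a positive solution of the coupled system. We prove a boundary Harnack principle which compares $(U_i)$ with $(\ell_i)$. For a single face this is Krylov's boundary estimate \cite{Kr}.

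Several ideas come from earlier work. The positivity is an analytic counterpart of the monotonicity of reflected processes of Harrison--Reiman type \cite{HR,KW}, and invariant cones of directions also underlie \cite{AB}. Convex penalties adapted to the reflection directions are due to Dupuis and Ishii \cite{DI}. The iteration in Lemma \ref{lem:positive} follows the proof of the scalar boundary Harnack principle by De Silva and Savin \cite{DS}.

Given Theorem \ref{thm:krylov}, the restriction of $u$ to $Y$ solves an equation without boundary, to which the interior Evans--Krylov theorem applies. Milakis and Silvestre \cite{MS} argue this way in a half-space. We pass to curved polyhedra by Caffarelli's perturbation method, using $(G)$ to control the approximating polynomials from one stratum to the next. The converse implications use Kondrat'ev's weighted spaces.

\section{A boundary Harnack principle on non-obtuse cones}\label{sec:cone}

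In this section we prove Theorem \ref{thm:krylov}. Write
\[
\Omega=\{\ell_1\ge0,\dots,\ell_k\ge0\},\qquad \ell_i(x)=\nu_i\cdot x,\qquad k\ge1.
\]
Choose $\sigma>0$ so that the Gram matrix of the $\nu_i$ has eigenvalues at least $\sigma$, and each $\nu_i\cdot\nu_j$ with $i\ne j$ is either $0$ or at most $-\sigma$. Constants in this section are \emph{universal}, meaning that they depend only on $n,\lambda,\Lambda,\sigma$.

Put $\Omega_r(x)=\Omega\cap B_r(x)$ and $\Omega_r=\Omega_r(0)$. Let $d=\min_i\ell_i$ be the distance to $\partial\Omega$. Let $e\in Y^\perp$ be the vector with $\ell_i(e)=1$ for all $i$, so that $1\le|e|\le C$. Let $\pi_i$ be the orthogonal projection onto $\nu_i^\perp$.

Join $i$ and $j$ when $\nu_i\cdot\nu_j<0$. The components of this graph correspond to the irreducible factors of $\Omega_0$. For a component $I$, let $z_I$ be the projection of $x$ onto the span of $\{\nu_i\}_{i\in I}$, and set $q_I=\frac12|z_I|^2$. Then $\nu_i\cdot Dq_I$ equals $\ell_i$ for $i\in I$ and vanishes for $i\notin I$.

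Let $\cP$ be the space of polynomials $P$ of degree at most two that satisfy the Neumann condition. This means that $DP(0)\in Y$ and each $\nu_i$ is an eigenvector of $D^2P$. Non-orthogonal eigenvectors have the same eigenvalue, so
\begin{equation}\label{eq:P}
\cP=\Big\{\sum_Ih_Iq_I+P_0(y):\ h_I\in\R,\ \deg P_0\le2\Big\}.
\end{equation}

In this section a \emph{solution} is a solution of the Neumann problem for $F(D^2u)=0$, for some uniformly elliptic $F$. This class is preserved by dilations, translations along $Y$, multiplication by nonzero constants, and addition of elements of $\cP$. Subtracting a multiple of $|x|^2$ arranges $F(0)=0$. In the interior, solutions satisfy $C^{1,\alpha}$ estimates and their directional derivatives lie in the Pucci class. So the Krylov--Safonov Harnack inequality applies to a directional derivative plus a constant, wherever that sum is nonnegative \cite[Theorem 4.3, Proposition 5.5, Corollary 5.7]{CC}.

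\subsection{Two maximum principles}

\begin{lemma}\label{lem:double}
Let $u$ be a bounded subsolution and $v$ a bounded supersolution for the same operator $F$, in a relative neighborhood of the closure of $O=\Omega_r(x_0)$. Let $t>0$, and let $\psi\in C^{1,1}(\R^n)$ be convex, with
\[
\psi(0)=0,\qquad \psi(\xi)\ge\frac{|\xi|^2}{2t},\qquad \psi\circ\pi_i\le\psi\quad\text{for all }i.
\]
Then
\[
w(x)=\max_{x'\in\overline O}\big(u(x')-v(x)-\psi(x'-x)\big)
\]
is a subsolution for $\cM^+$ in $\Omega_{r-\rho}(x_0)$, where $\rho=(2t\osc u)^{1/2}$.
\end{lemma}

\begin{proof}
On each line parallel to $\nu_i$, the convex function $\psi$ has a minimum on $\nu_i^\perp$. Hence
\begin{equation}\label{eq:sign}
\pm\,\nu_i\cdot\xi\ge0\quad\Longrightarrow\quad\pm\,\nu_i\cdot D\psi(\xi)\ge0.
\end{equation}
Suppose $w-\phi$ has a local maximum at $\bar x\in\Omega_{r-\rho}(x_0)$, with $\nu_i\cdot D\phi(\bar x)<0$ whenever $\ell_i(\bar x)=0$. A maximizer $\bar x'$ for $w(\bar x)$ lies within distance $\rho$ of $\bar x$, so it lies in $O$. For small $\eps>0$ the function
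\[
\big[u(x')+\eps e\cdot x'-|x'-\bar x'|^4\big]-\big[v(x)+\phi(x)+|x-\bar x|^4\big]-\psi(x'-x)
\]
has a local maximum at a point $(x',x)$ which tends to $(\bar x',\bar x)$ as $\eps\to0$.

Replace $\psi$ by a quadratic polynomial touching it from above at $x'-x$, and apply the theorem on sums \cite[Theorem 3.2]{CIL}. We obtain $(p',B')\in\overline J^{2,+}_\Omega u(x')$ and $(p,B)\in\overline J^{2,-}_\Omega v(x)$ with
\begin{gather*}
p'=D\psi(x'-x)-\eps e+4|x'-\bar x'|^2(x'-\bar x'),\\
p=D\psi(x'-x)-D\phi(\bar x)+o(1),\qquad B'-B\le D^2\phi(\bar x)+o(1).
\end{gather*}
If $\ell_i(x')=0$, then $\nu_i\cdot(x'-x)\le0$ and $\nu_i\cdot(x'-\bar x')\le0$, so $\nu_i\cdot p'\le-\eps$ by \eqref{eq:sign}. If $\ell_i(x)=0$ and $\eps$ is small, then $\ell_i(\bar x)=0$ and $\nu_i\cdot(x'-x)\ge0$, so $\nu_i\cdot p>0$. These strict inequalities persist for the approximating jets. Therefore $F(B')\ge0\ge F(B)$, and so $\cM^+(B'-B)\ge0$. Letting $\eps\to0$ gives $\cM^+(D^2\phi(\bar x))\ge0$.
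\end{proof}

\begin{lemma}\label{lem:layer}
There is a universal function $\eta$, with $\eta(\delta)\to0$ as $\delta\to0$, such that the following holds. Let $x_0\in\Omega$, and let $w$ be a bounded subsolution for $\cM^+$ in $\Omega_r(x_0)$. If $w\le a$ on $\Omega_r(x_0)\cap\{d\ge\delta r\}$, then
\[
w(x_0)\le a+\eta(\delta)\sup_{\Omega_r(x_0)}(w-a)^+ .
\]
\end{lemma}

\begin{proof}
Assume $a=0$ and put $\rho=\delta r$. Take $x\in\Omega$ with $\overline B_{5|e|\rho}(x)\subset B_r(x_0)$, and let $S$ exceed the supremum of $w^+$ on this closed ball. Put $x_1=x+2\rho e$, so that $\overline B_\rho(x_1)\subset\{d\ge\rho\}$. On $\Omega\cap\{\rho\le|\cdot-x_1|\le3|e|\rho\}$ consider
\[
\phi=\frac{1-(|\cdot-x_1|/\rho)^{-m}}{1-(3|e|)^{-m}},\qquad m=\frac{n\Lambda}{\lambda}.
\]
Then $\cM^+(D^2\phi)<0$. Also $\nu_i\cdot D\phi<0$ on $\Gamma_i$, because $\ell_i(x_1)>0$. So $w-S\phi$ attains its maximum on one of the two spheres, where it is nonpositive. Hence $w(x)\le\vartheta S$, where $\vartheta=\phi(x)<1$ is universal. This bound can be iterated $\lfloor(6|e|\delta)^{-1}\rfloor$ times, starting from $x_0$.
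\end{proof}

\begin{lemma}\label{lem:lip}
Solutions are locally Lipschitz. If $u$ is a solution in $\Omega_1(x_0)$ with $F(0)=0$ and $|u|\le1$, then $|Du|\le C$ in the interior of $\Omega_{7/8}(x_0)$.
\end{lemma}

\begin{proof}
It suffices to prove the second statement. Apply Lemma \ref{lem:double} with $v=u$, $O=\Omega_{31/32}(x_0)$ and $\psi=|\xi|^2/2t$. For small $t$, the function $w\ge0$ is a subsolution where $s(x):=\frac{15}{16}-|x-x_0|$ is positive. Let $S$ be the supremum of $s^2w$ on that set.

Fix $x$ with $s(x)>0$ and put $r=s(x)/2$. At a point $x_1\in\Omega_r(x)$ with $d(x_1)\ge\delta r$, the interior gradient estimate and the bound $|u|\le1$ give
\[
|u(x')-u(x_1)|\le C(\delta r)^{-1}|x'-x_1|\quad\text{for all }x'\in\overline O.
\]
So $w(x_1)\le Ct(\delta r)^{-2}$. Lemma \ref{lem:layer} now gives $w(x)\le Ct(\delta r)^{-2}+\eta(\delta)Sr^{-2}$. Choosing $\delta$ with $4\eta(\delta)\le\frac12$, we get $S\le Ct$. Finally, for $x\in\Omega_{7/8}(x_0)$ and $x'$ close to $x$, the choice $t=|x'-x|$ gives $u(x')-u(x)\le C|x'-x|$.
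\end{proof}

\subsection{Positivity of the normal derivatives}
Let $I$ be a union of components. For a solution $u$, define in the interior
\[
U_i=\nu_i\cdot Du,\qquad N=\dist(Du,K),\quad\text{where }K=\{p:\nu_i\cdot p\ge0\text{ for all }i\in I\}.
\]
Thus $U_i\ge-N$ for $i\in I$. The next lemma is where non-obtuseness enters.

\begin{lemma}\label{lem:N}
Let $u$ be a solution in $\Omega_r(x_0)$, with $x_0\in\mathring\Omega$. If $N=0$ on $\Omega_r(x_0)\cap\{d\ge\delta r\}$, then
\[
N(x_0)^2\le\eta(4\delta)\sup_{\Omega_r(x_0)}N^2 .
\]
\end{lemma}

\begin{proof}
The polar cone $K^\circ$ is generated by the vectors $-\nu_i$, $i\in I$. We claim that $\pi_jK^\circ\subset K^\circ$ for every $j$. If $j\notin I$, then $\pi_j$ fixes $K^\circ$. If $j\in I$, then $\pi_j\nu_j=0$ and, because the angles are non-obtuse,
\[
\pi_j\nu_i=\nu_i+|\nu_i\cdot\nu_j|\,\nu_j\qquad(i\ne j).
\]
This proves the claim. Since $\pi_j$ is $1$-Lipschitz, the function
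\[
\psi(\xi)=\frac{|\xi|^2}{2t}+\frac{\dist(\xi,K^\circ)^2}{2t^2}
\]
satisfies the hypotheses of Lemma \ref{lem:double}. Take $v=u$ and $O=\Omega_{3r/4}(x_0)$ there, and let $L_0$ be the Lipschitz constant of $u$ on $O$. For small $t$, the function $w$ is a subsolution in $\Omega_{r/2}(x_0)$, and maximizers satisfy $|x'-x|\le2L_0t$.

For $|p|\le L_0$, projecting $\xi$ onto $K^\circ$ shows that
\[
p\cdot\xi\le\dist(p,K)|\xi|+L_0\dist(\xi,K^\circ)\le\psi(\xi)+\tfrac t2\dist(p,K)^2+\tfrac12L_0^2t^2 .
\]
We integrate along the segment from $x$ to $x'$, first for interior $x$ and then for all $x$ by continuity. This gives
\[
w(x)\le\tfrac t2\sup_{\Omega_{3L_0t}(x)}N^2+\tfrac12L_0^2t^2 .
\]
For small $t$ the first term vanishes where $d\ge2\delta r$. Lemma \ref{lem:layer}, applied in $\Omega_{r/2}(x_0)$, yields
\[
w(x_0)\le\tfrac12L_0^2t^2+\tfrac t2\,\eta(4\delta)\sup_{\Omega_r(x_0)}N^2 .
\]
For a lower bound, let $p^\circ$ be the projection of $Du(x_0)$ onto $K^\circ$, so that $|p^\circ|=N(x_0)$. The choice $x'=x_0+tp^\circ$ gives $w(x_0)\ge\frac t2N(x_0)^2+o(t)$. Divide by $t$ and let $t\to0$.
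\end{proof}

\begin{lemma}\label{lem:positive}
There is a universal $\delta>0$ with the following property. Let $u$ be a solution in $\Omega_r(x_0)$, with $x_0\in\mathring\Omega$. Suppose that for some $a>0$,
\begin{equation}\label{eq:almost}
N\le a\ \text{ in }\Omega_r(x_0),\qquad U_i\ge a\ \text{ in }\Omega_r(x_0)\cap\{d\ge\delta r\}\ \text{ for all }i\in I.
\end{equation}
Then $U_i(x_0)\ge0$ for all $i\in I$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:N}, applied on balls of radius $r/4$, gives $N\le\eta'a$ in $\Omega_{3r/4}(x_0)$, where $\eta'=\eta(16\delta)^{1/2}$. So $U_i+\eta'a\ge0$ there.

Let $x\in\Omega_{r/2}(x_0)$ with $d(x)\ge\delta r/2$. The segment from $x$ to $x+\delta re/2$ ends in $\{d\ge\delta r\}$. For small $\delta$, its open $\delta r/2$-neighborhood lies in the interior of $\Omega_{3r/4}(x_0)$. Harnack's inequality along this segment gives $U_i(x)+\eta'a\ge c_0a$, with $c_0\in(0,1)$ independent of $\delta$.

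Fix $\delta$ so that $\eta'\le c_0/2$. Then \eqref{eq:almost} holds again with $(r,a)$ replaced by $(r/2,c_0a/2)$. Iterating gives $N(x_0)=0$.
\end{proof}

\begin{lemma}\label{lem:osc}
Let $I$ be a single component. Let $u$ be a solution in $\Omega_1$ with $0\le U_i\le\ell_i$ for all $i\in I$. Then, for a universal $c>0$, one of the following holds in $\Omega_{1/2}$:
\[
U_i\ge c\,\ell_i\ \text{ for all }i\in I,\qquad\text{or}\qquad U_i\le(1-c)\ell_i\ \text{ for all }i\in I.
\]
\end{lemma}

\begin{proof}
Let $x_*=e/(2|e|)$. Replacing $u$ by $q_I-u$ if necessary, we may assume that $U_j(x_*)\ge\ell_j(x_*)/2$ for some $j\in I$. We prove the first alternative.

We first show that a universal positive lower bound for $U_j(x_*)$ gives one for $U_i(x_*)$ whenever $\nu_i\cdot\nu_j<0$. There are a universal $\rho\in(0,\frac18)$ and a point $x_1\in\Gamma_j\cap B_{1/4}$ with $\ell_m(x_1)\ge3\rho$ for all $m\ne j$. Consider the parallelogram
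\[
x(s,s')=x_1-s\nu_i+s'\nu_j,\qquad 0\le s,s'\le\rho.
\]
It lies in $\Omega_{1/2}$, and $d(x(s,s'))\ge\min\{\rho,\sigma s+s'\}$. By Harnack's inequality there is a universal $b\in(0,\rho]$ with $U_j\ge b$ on the side $s=\rho$. On the side $s=0$ we have $U_j\le\ell_j=s'$, and everywhere $U_i\ge0$. Going from $x(\rho,0)$ to $x(0,0)$ by way of $x(\rho,b)$ and $x(0,b)$, we find
\[
\int_0^\rho U_i(x(s,0))\,ds=u(x(0,0))-u(x(\rho,0))\ge b^2+0-\frac{b^2}2=\frac{b^2}2 .
\]
Since $U_i\le1$, there is $s\in[b^2/4,\rho]$ with $U_i(x(s,0))\ge b^2/4$. This point is at a universal distance from $\partial\Omega$. So Harnack's inequality bounds $U_i(x_*)$ from below.

As $I$ is connected, all the $U_i(x_*)$ with $i\in I$ are bounded below. Another use of Harnack's inequality gives a universal $c>0$ with $U_i\ge2c$ on $\Omega_{3/4}\cap\{d\ge\delta/4\}$, where $\delta$ is from Lemma \ref{lem:positive}. Now $Du\in K$ and $|Dq_I|\le1$ in $\Omega_1$. Therefore $u-cq_I$ satisfies \eqref{eq:almost} with $a=c$ and $r=1/4$, for every $x_0\in\Omega_{1/2}$. Lemma \ref{lem:positive} gives $U_i-c\ell_i\ge0$.
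\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:krylov}]
By Lemma \ref{lem:lip}, $|Du|\le C_0$ in $\Omega_{7/8}$. Take $I=\{1,\dots,k\}$, so that $K=\Omega$, and put $b=16C_0/\delta$. The solutions $\pm u+\frac b2|x|^2$ satisfy \eqref{eq:almost} with $a=C_0$ and $r=1/8$, for every $x_0\in\Omega_{3/4}$. Hence
\[
|U_i|\le b\,\ell_i\quad\text{in }\Omega_{3/4},\qquad i=1,\dots,k.
\]

Now fix a component $I$ and $y\in Y\cap B_{1/2}$. For $r\le1/4$, let $[m_r,M_r]$ be the smallest closed interval containing the values of all the quotients $U_i/\ell_i$, $i\in I$, in the interior of $\Omega_r(y)$. If $M_r>m_r$, Lemma \ref{lem:osc} applies to
\[
x\mapsto\frac{(u-m_rq_I)(y+rx)}{(M_r-m_r)r^2}.
\]
So in all cases $M_{r/2}-m_{r/2}\le(1-c)(M_r-m_r)$. It follows that there are a universal $\alpha_1\in(0,1)$ and a number $h_I(y)\in[-b,b]$ with
\[
\Big|\frac{U_i(x)}{\ell_i(x)}-h_I(y)\Big|\le C|x-y|^{\alpha_1}\qquad\text{for }x\in\mathring\Omega\cap B_{3/4},\ i\in I.
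\]
Letting $x\to y'\in Y$ shows that $|h_I(y)-h_I(y')|\le C|y-y'|^{\alpha_1}$.

Set $A(y)z=\sum_Ih_I(y)z_I$. For $x=(z,y)$ and $i\in I$,
\[
|\nu_i\cdot(D_zu-A(y)z)|=|U_i-h_I(y)\ell_i|\le C|z|^{1+\alpha_1}.
\]
Since the $\nu_i$ form a basis of $Y^\perp$, the theorem follows.
\end{proof}

\section{The implication $(G)\Rightarrow(R)$}

We begin with constant coefficients, in the notation of Section \ref{sec:cone}.

\begin{prop}\label{prop:flat}
There are universal $\bar\alpha\in(0,1)$ and $C$ with the following property. Let $F$ be concave or convex, and let $u$ be a bounded solution for $F$ in $\Omega_1$. Then there is $P\in\cP$ with
\[
|u-P|\le C\big(\sup|u|+|F(0)|\big)|x|^{2+\bar\alpha}\quad\text{in }\Omega_{1/4}.
\]
The same holds for $\Omega=\R^n$.
\end{prop}

\begin{proof}
For $\Omega=\R^n$ this is the Evans--Krylov theorem \cite[Theorem 6.6]{CC}. Otherwise, normalize so that $F(0)=0$ and $|u|\le1$. Put $u_0(y)=u(0,y)$. Integrating the estimate of Theorem \ref{thm:krylov} gives, for $y_0\in Y\cap B_{1/2}$ and $x=(z,y)\in\Omega_{1/2}$,
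\begin{equation}\label{eq:expand}
\big|u(z,y)-u_0(y)-\tfrac12z\cdot A(y_0)z\big|\le C|x-y_0|^{2+\alpha_1}.
\end{equation}
If $Y=\{0\}$ we are done. If not, we claim that
\begin{equation}\label{eq:trace}
F\big(A(y)\oplus D^2u_0\big)=0\quad\text{in }Y\cap B_{1/2}
\end{equation}
in the viscosity sense.

Suppose $u_0-\phi$ has a local maximum at $y_0$. For $\eps>0$ put
\[
\Phi=\phi(y)+\tfrac12z\cdot A(y_0)z+\eps|x-y_0|^2 .
\]
This function satisfies the Neumann condition, and by \eqref{eq:expand}, $u-\Phi$ has a strict local maximum at $y_0$. The function $\Phi-\eps'e\cdot x$ has inward normal derivative $-\eps'$ on every face. For small $\eps'>0$ it is therefore a test function for $u$, at a point which tends to $y_0$ as $\eps'\to0$. Letting $\eps'\to0$ and then $\eps\to0$ gives $F(A(y_0)\oplus D^2\phi(y_0))\ge0$. The other inequality is proved in the same way.

The operator in \eqref{eq:trace} is uniformly elliptic and concave or convex. It is $\alpha_1$-H\"older in $y$, uniformly in the matrix variable. By the Evans--Krylov theorem and Caffarelli's Schauder estimate \cite[Theorems 6.6 and 8.1]{CC}, there are a universal $\bar\alpha\le\alpha_1$ and a quadratic polynomial $P_0$ with $|u_0-P_0|\le C|y|^{2+\bar\alpha}$ in $Y\cap B_{1/4}$. By \eqref{eq:expand}, the polynomial $P=P_0(y)+\frac12z\cdot A(0)z$ has the required property.
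\end{proof}

\subsection{Curved faces and variable coefficients}
We work in a chart. Let $Q=\{x_1\ge0,\dots,x_k\ge0\}$, and write $Q_r(p)=Q\cap B_r(p)$ and $Q_r=Q_r(0)$. The metric $g$ is smooth on $\overline{Q_1}$. With $\beta_i=\nabla^gx_i$, the boundary condition reads $\beta_i\cdot Du=0$ on $\{x_i=0\}$. We treat two cases together.

\smallskip
\emph{Case $m=1$.} The angles are non-obtuse, and $\gamma\in(1,2)$ is arbitrary.

\emph{Case $m=2$.} Assertion $(G)$ holds, and $\gamma=2+\alpha$ with $0<\alpha<\bar\alpha$.
\smallskip

In the second case, (G1) and compactness provide a single $\sigma$ for all tangent cones of $M$, and $\bar\alpha$ is the corresponding exponent from Proposition \ref{prop:flat}. We shrink and dilate the chart so that each edge in $\overline{Q_1}$ is everywhere acute or everywhere right-angled.

\begin{theorem}\label{thm:local}
In either case, let $F$ be concave or convex and satisfy \eqref{eq:structure}. Then every bounded solution of \eqref{eq:main} in $Q_1$ satisfies
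\[
|u|_{C^{m,\gamma-m}(Q_{1/2})}\le C\big(1+\sup|u|\big),
\]
where $C$ depends only on $g,\lambda,\Lambda,L,\alpha,\gamma$.
\end{theorem}

Constants in the proof have the same dependence. For $p\in Q_{1/2}$, let $I(p)=\{i\le k:p_i=0\}$. Let $J_p$ be the space of polynomials $P$ of degree at most $m$ such that
\[
\beta_i\cdot DP=O(|x-p|^m)\quad\text{on }\{x_i=0\},\qquad i\in I(p).
\]
We write $|P|$ for the norm of the coefficients of $P$.

Let us first explain the meaning of (G2), so take $m=2$. If $P\in J_p$, then $X=\nabla P(p)$ is tangent to the faces through $p$. Given such an $X$, the remaining conditions on $P$ are
\[
\nabla^2P(\nu_i,Z)+\langle X,\nabla_Z\nu_i\rangle=0\qquad\text{at $p$, for }Z\perp\nu_i .
\]
By the symmetry of the second fundamental form, they say that for some numbers $h_i$,
\begin{equation}\label{eq:jet}
\nabla^2P(p)\,\nu_i=h_i\nu_i-\nabla_X\nu_i,\qquad i\in I(p).
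\end{equation}
The $\nu_i$ are linearly independent. So a symmetric endomorphism with the values \eqref{eq:jet} exists if and only if $\langle h_i\nu_i-\nabla_X\nu_i,\nu_j\rangle$ is symmetric in $i,j$. This is the equation $\tau_{ij}(X)=(h_j-h_i)\cos\theta_{ij}$. Thus \emph{\textup{(G2)} holds at $p$ exactly when every $X$ tangent to the faces through $p$ is the gradient at $p$ of an element of $J_p$.}

\begin{lemma}\label{lem:correct}
Let $p\in Q_{1/2}$ and $0<r\le1$. Let $P$ have degree at most $m$, and let $b_i$ be the restriction of $\beta_i\cdot DP$ to $\{x_i=0\}$. Then there is $P'\in J_p$ with
\[
\sup_{B_r(p)}|P-P'|\le C\sum_{i\in I(p)}\sum_{j<m}r^{j+1}|D^jb_i(p)| .
\]
\end{lemma}

\begin{proof}
Put $I=I(p)$. The $\beta_i$ are uniformly independent. So we can arrange $b_i(p)=0$ by subtracting an affine function which vanishes at $p$ and has gradient at most $C\sum|b_i(p)|$. This settles the case $m=1$, and it changes each $Db_i(p)$ by at most $C\sum|b_i(p)|$.

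Now let $m=2$ and $b_i(p)=0$. Subtracting $\frac12B(x-p,x-p)$ from $P$ subtracts
\[
T_pB=\big(B(\beta_i(p),\cdot)|_{\{x_i=0\}}\big)_{i\in I}
\]
from $(Db_i(p))_{i\in I}$. By (G2), the vector $(Db_i(p))_{i\in I}$ lies in the image of $T_p$.

For fixed $I$, the map $T_p$ is defined and continuous for $p$ in the compact set $\overline{Q_{1/2}}\cap\{x_i=0,\ i\in I\}$. Its kernel consists of the Hessians of the polynomials \eqref{eq:P} for the cone $\{x_i\ge0,\ i\in I\}$ with the metric $g(p)$. By (G1), the dimension of this kernel is independent of $p$. Hence $T_p$ has a right inverse on its image, bounded uniformly in $p$.
\end{proof}

Let $\rho(p)$ be the smallest positive number among $p_1,\dots,p_k$, or $+\infty$ if there is none.

\begin{lemma}\label{lem:step}
There is $\eps\in(0,\frac14)$ with the following property. Let $u$ be as in Theorem \ref{thm:local}. Suppose that $p\in Q_{1/2}$, $0<r\le\min\{\eps,\rho(p)\}$, $P\in J_p$ and $\mu>0$ satisfy
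\[
1+|P|\le\eps\mu,\qquad \sup_{Q_r(p)}|u-P|\le\mu r^\gamma .
\]
Then there are $\kappa\in[\eps,\frac12]$ and $P'\in J_p$ with $\sup_{Q_{\kappa r}(p)}|u-P'|\le\mu(\kappa r)^\gamma$.
\end{lemma}

\begin{proof}
Suppose the statement fails along a sequence $\eps_j\to0$. We omit the index $j$ from the data $u,F,p,r,P,\mu$. Passing to a subsequence, we may assume that $I(p)=I$ is fixed, that $p\to p_\infty$, and that the operators are all concave or all convex. On the fixed domain $D=B_1\cap\{x_i\ge0,\ i\in I\}$, set
\[
v_j(x)=\frac{(u-P)(p+rx)}{\mu r^\gamma},\qquad\text{so that }|v_j|\le1 .
\]

\emph{The rescaled problem.} Write $x'=p+rx$. The function $v_j$ solves $F_j(D^2v_j,Dv_j,x)=0$, where
\[
F_j(B,\xi,x)=\frac{r^{2-\gamma}}{\mu}F\big(D^2P+\mu r^{\gamma-2}B,\ DP(x')+\mu r^{\gamma-1}\xi,\ u(x'),\ x'\big).
\]
We have $|u(p)|\le C|P|+\mu r^\gamma$ and $|u(x')-u(p)|\le Cr|P|+2\mu r^\gamma$. Since $\gamma\le2+\alpha$ and $\gamma<3$, condition \eqref{eq:structure} gives
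\begin{equation}\label{eq:frozen}
|F_j(B,\xi,x)-F_j(B,0,0)|\le C(\eps_j+r+r^\alpha)(1+|B|+|\xi|).
\end{equation}
Since $P\in J_p$, the boundary condition on $\{x_i=0\}$ becomes
\[
\beta_i(x')\cdot Dv_j=O\big(r^{m+1-\gamma}|P|/\mu\big)=o(1).
\]

The bounded function $v_j$ is touched from above and from below, at interior points, by paraboloids with bounded coefficients. With \eqref{eq:frozen}, this shows that $F_j(0,0,0)$ is bounded. So a subsequence of the $F_j$ converges locally uniformly to an operator $F_\infty(B)$. It is concave or convex, and uniformly elliptic with respect to $g(p_\infty)$.

\emph{Compactness up to the corners.} In the interior,
\[
\cM^+(D^2v_j)\ge-C(1+|Dv_j|),\qquad \cM^-(D^2v_j)\le C(1+|Dv_j|).
\]
By the interior H\"older estimate for viscosity solutions \cite{Tr}, a subsequence converges locally uniformly in $\mathring D$. Let $\overline v$ and $\underline v$ be the upper and lower relaxed limits of this subsequence on $D$. The boundary inequalities in our definition are strict, so the usual stability argument \cite[\S6]{CIL} applies. It shows that $\overline v$ is a subsolution and $\underline v$ a supersolution for $F_\infty$, on a cone which is non-obtuse for the constant metric $g(p_\infty)$. They agree, and are continuous, in $\mathring D$.

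Fix $x_0\in D$, and apply Lemma \ref{lem:double} to $\overline v,\underline v$ in a small ball about $x_0$, with $\psi=|\xi|^2/2t$ computed in the metric $g(p_\infty)$. The resulting subsolution satisfies $\overline v-\underline v\le w\le2$. As $t\to0$ it tends to zero uniformly on compact subsets of the interior. Lemma \ref{lem:layer} therefore gives $(\overline v-\underline v)(x_0)\le2\eta(\delta)$ for every $\delta>0$. Hence $\overline v=\underline v=:v$ on $D$, and $v_j\to v$ uniformly on compact subsets of $D$.

\emph{Conclusion.} Apply Proposition \ref{prop:flat} to $v$ near $0$. Let $\Pi$ be the polynomial it provides if $m=2$, and the affine part of that polynomial if $m=1$. Then $\Pi$ satisfies the Neumann condition for $g(p_\infty)$, and $v-\Pi=o(|x|^\gamma)$. Fix $\kappa\in(0,\frac12]$ with $|v-\Pi|\le\kappa^\gamma/2$ on $D\cap B_\kappa$.

Apply Lemma \ref{lem:correct} to the polynomial $\Pi((\cdot-p)/r)$. Because $\beta_i(p)\to\beta_i(p_\infty)$ and $r\to0$, the right-hand side of its estimate tends to zero. Let $\Pi_j\in J_p$ be the corrected polynomial. For large $j$ we have $\kappa\ge\eps_j$, and $P'=P+\mu r^\gamma\Pi_j$ satisfies the conclusion. This is a contradiction.
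\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Put $E=1+\sup|u|$. We show that each $p\in Q_{1/2}$ has a polynomial $P_p\in J_p$ with
\begin{equation}\label{eq:pointwise}
|P_p|\le CE,\qquad |u(x)-P_p(x)|\le CE|x-p|^\gamma\quad\text{for }x\in Q_1 .
\end{equation}
The theorem then follows by comparing $P_p$ and $P_{p'}$ on a ball of radius comparable to $|p-p'|$.

In Lemma \ref{lem:step}, comparing the two approximations on $Q_{\kappa r}(p)$ gives
\begin{equation}\label{eq:increment}
\sup_{B_r(p)}|P'-P|\le C_1\mu r^\gamma,\qquad |P'-P|\le C_1\mu r^{\gamma-m}.
\end{equation}
Fix $r_0\in(0,\eps]$ so that $C_1\sum_{l\ge0}(2^{-l}r_0)^{\gamma-m}\le\eps/2$. We argue by downward induction on the number of elements of $I(p)$. Put $\rho=\min\{r_0,\rho(p)\}$. We first find $P\in J_p$ with
\begin{equation}\label{eq:start}
|P|\le CE,\qquad |u(x)-P(x)|\le CE\max\{\rho,|x-p|\}^\gamma\quad\text{for }x\in Q_1 .
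\end{equation}

If $\rho=r_0$, take $P=0$. This includes the first case of the induction, $I(p)=\{1,\dots,k\}$. Otherwise $p_i=\rho$ for some $i\le k$. Let $p'$ be obtained from $p$ by setting that coordinate to zero. Then $p'\in Q_{1/2}$ and $I(p')\supsetneq I(p)$, so \eqref{eq:pointwise} holds at $p'$. The functions $b_i$, $i\in I(p)$, associated with $P_{p'}$ vanish to order $m$ at $p'$. Hence $|D^jb_i(p)|\le CE\rho^{m-j}$ for $j<m$. Lemma \ref{lem:correct} gives $P\in J_p$ with $\sup_{B_\rho(p)}|P-P_{p'}|\le CE\rho^{m+1}$. Therefore
\[
|(P-P_{p'})(x)|\le CE\rho\max\{\rho,|x-p|\}^m\quad\text{for all }x,
\]
and \eqref{eq:start} follows.

Now take $\mu=C'E$, with $C'$ so large that $1+|P|\le\eps\mu/2$ and $\sup_{Q_\rho(p)}|u-P|\le\mu\rho^\gamma$. Apply Lemma \ref{lem:step} repeatedly, starting at $r=\rho$. By \eqref{eq:increment} and the choice of $r_0$, every polynomial $P'$ so produced satisfies $1+|P'|\le\eps\mu$. So the iteration never stops, and the polynomials converge to some $P_p\in J_p$. Consecutive radii have ratio in $[\eps,\frac12]$. Summing \eqref{eq:increment} gives \eqref{eq:pointwise} for $|x-p|\le\rho$. Together with \eqref{eq:start}, it also gives \eqref{eq:pointwise} for $|x-p|\ge\rho$.
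\end{proof}

The case $m=2$ proves $(G)\Rightarrow(R)$. It also proves Theorem \ref{thm:EK}. Indeed, a flat non-obtuse cone satisfies (G1) and (G2), and dividing $u$ by $\|u\|_{L^\infty}+|f|_{C^\alpha}$ normalizes both $\sup|u|$ and $L$.

The case $m=1$ gives the $C^{1,\beta}$ statement in Theorem \ref{thm:C1}. For the $W^{2,q}$ statement, let $p\in Q_{1/2}$ be an interior point and $r=\min\{r_0,\rho(p)\}$. By \eqref{eq:pointwise}, the function $(u-P_p)(p+r\,\cdot)/(Er^\gamma)$ is bounded in $B_1$. Since $u$ is Lipschitz, its rescaled equation satisfies \eqref{eq:structure} with a constant independent of $p$. After decreasing $\alpha$, we apply the case $m=2$ with no faces, and obtain $|D^2u(p)|\le CEr^{\gamma-2}$. This is $q$-integrable once $(2-\gamma)q<1$, and $\gamma<2$ is arbitrary.

\begin{proof}[Proof of Corollary \ref{cor:exist}]
We may assume $F(0)=0$. Let $x_0\in\mathring\Omega$, and let $u\in C^2(\Omega)$ satisfy the Neumann condition. At a boundary point, the gradient of $u-\eps|x-x_0|^2$ has positive inner product with the inward normal of each face through that point. So it points into $\Omega$, and the maximum is attained in the interior. This maximum principle gives uniqueness, and the bound $\sup|u|\le\sup|f|$ for all the equations below. Theorem \ref{thm:local} then bounds $|u|_{C^{2,\alpha}}$.

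The problem $\lambda\Delta u-u=f$ has a weak solution. It is a viscosity solution, by the argument at the start of Section \ref{sec:converse}, and hence is $C^{2,\alpha}$. By the method of continuity, each uniformly elliptic $a^{ij}(x)D_{ij}-1$ with $a^{ij}\in C^\alpha$ is an isomorphism from the Neumann functions in $C^{2,\alpha}$ onto $C^\alpha$. For smooth $F$, the implicit function theorem and the a priori bound now solve the equations for $(1-t)\lambda\tr+tF$, $0\le t\le1$. For general $F$, mollify and pass to the limit.
\end{proof}

\section{The implications $(R)\Rightarrow(H)\Rightarrow(G)$}\label{sec:converse}

For $(R)\Rightarrow(H)$, it suffices to see that a weak Neumann harmonic function $u$ is a viscosity solution. It is continuous by the De Giorgi--Nash--Moser theorem for Lipschitz domains. Suppose $u-\phi$ has a strict local maximum, equal to $0$, at a point where $\Delta_g\phi<0$ and all the $\partial_{\nu_i}\phi$ are negative. Test the equation with $\zeta=(u-\phi+\eps)^+$ near that point. For small $\eps>0$ we get
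\[
\int|\nabla\zeta|^2=\int\zeta\,\Delta_g\phi+\sum_i\int_{\Gamma_i}\zeta\,\partial_{\nu_i}\phi<0,
\]
which is absurd. The same argument applies to $-u$.

For $(H)\Rightarrow(G)$ we construct harmonic functions with a prescribed leading term. Near $p\in M$, choose coordinates in which $p=0$, the metric $g(0)$ is Euclidean, and $M$ is a polyhedral cone $\Omega$.

\begin{lemma}\label{lem:leading}
Let $\Phi$ be a weak Neumann harmonic function on the flat cone $\Omega$, homogeneous of degree $\gamma\ge1$. Then there is a weak Neumann $g$-harmonic function $u$ near $p$ such that $r^{-\gamma}u(r\,\cdot)\to\Phi$ in $L^2(\Omega_1)$ as $r\to0$.
\end{lemma}

\begin{proof}
Let $\mu_j$ be the Neumann eigenvalues of $\Omega\cap S^{n-1}$. Choose $s\in(\gamma,\gamma+1)$ with $s(s+n-2)\ne\mu_j$ for all $j$, and put
\[
\|Z\|^2=\int_\Omega|Z|^2|x|^{2-n-2s}.
\]
There is a linear map $Z\mapsto v=SZ$, defined on vector fields with $\|Z\|<\infty$, such that
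\[
\|Dv\|+\big\|v/|x|\big\|\le C\|Z\|,\qquad \int_\Omega Dv\cdot D\zeta=\int_\Omega Z\cdot D\zeta\quad\text{for all }\zeta\in C_c^1(\R^n\setminus\{0\}).
\]
This is Kondrat'ev's construction \cite{Ko}. One expands in eigenfunctions of the link and takes the Mellin transform along the line $s+i\xi$. The estimate follows from Plancherel's theorem and the bound
\[
|\mu_j-(s+i\xi)(s+i\xi+n-2)|\ge c(1+\xi^2+\mu_j).
\]

Let $T=\mathrm{Id}-\sqrt{\det g}\,g^{-1}$ in $\Omega_\eps$, and $T=0$ elsewhere. Then $|T|\le C\min\{|x|,\eps\}$. Since $s<\gamma+1$, we have $\|TD\Phi\|<\infty$. For small $\eps$, the contraction principle solves $v=S(TD\Phi+TDv)$. Then $u=\Phi+v$ has finite energy in $\Omega_\eps$, and satisfies the weak Neumann equation for $\Delta_g$ in $\Omega_\eps\setminus\{0\}$. A point has zero capacity, so the equation holds in $\Omega_\eps$. Finally $\int_{\Omega_r}v^2\le Cr^{n+2s}$ and $s>\gamma$, which gives the convergence.
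\end{proof}

Let $p$ lie on exactly two faces, with dihedral angle $\theta$. In polar coordinates $(\varrho,\vartheta)$ on the normal plane, apply Lemma \ref{lem:leading} to
\[
\Phi=\varrho^{\gamma}\cos\gamma\vartheta,\qquad \gamma=\pi/\theta>1 .
\]
If $u\in C^{m,\beta}$ with $m+\beta>\gamma$, then $\Phi$ is a limit of rescalings of the Taylor polynomial of $u$. So $\Phi$ is a polynomial, and $\gamma$ is an integer. Such points $p$ are dense in each edge. An obtuse angle gives $1<\gamma<2$, which proves the converse statement in Theorem \ref{thm:C1}.

Now assume $(H)$. The same argument shows that every dihedral angle lies in
\[
\Big(0,\frac{\pi}{2+\alpha}\Big]\cup\Big\{\frac\pi2\Big\}.
\]
Since the angles are continuous, (G1) follows.

Next let $p$ be any point, and let $X$ be tangent to all faces through $p$. Apply Lemma \ref{lem:leading} to $\Phi=X\cdot x$. The resulting function $u$ is $C^2$ and has $\nabla u(p)=X$. It satisfies the Neumann condition classically, so its Hessian at $p$ satisfies \eqref{eq:jet}. As we saw, this implies (G2). The proof of Theorem \ref{thm:main} is complete. \qed

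\medskip

The last step used only $C^2$ regularity. So wherever (G2) fails, some local Neumann harmonic function is not $C^2$.

\begin{example}\label{ex:twist}
Let the origin be an interior point of a one-dimensional face of a non-obtuse polytope in $\R^{n-1}\times\R$, with that face on the $y$-axis. Let $S$ be a skew-symmetric map of $\R^{n-1}$. Deform the polytope by
\[
(z,y)\mapsto\big(\exp(\eps y\chi S)z,\ y\big),
\]
where $\chi$ is a cutoff function with small support, equal to $1$ near the origin, and $\eps>0$ is small. Along the axis near the origin, the normals are $\exp(\eps yS)\nu_i$. Hence
\[
\tau_{ij}(\partial_y)=2\eps\,S\nu_i\cdot\nu_j .
\]

(i) Take the regular simplex in $\R^4$. Three faces contain the axis. Let $S$ generate the rotations about the line of symmetry of their normal cross-section. For small $\eps$ all dihedral angles remain strictly acute. But $\tau_{12}=\tau_{23}=\tau_{31}\ne0$ at the origin, while the three angles there are equal. So (G2) fails.

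(ii) Take the cube in $\R^3$, and let $S$ be the rotation of $\R^2$ by $\pi/2$. All angles remain equal to $\pi/2$, but $\tau_{12}\ne0$. Here the function $u$ obtained from $\Phi=y$ is not even $C^{1,1}$. If it were, then $(u(rx)-ry)/r^2$ would subconverge in $C^1_{\rm loc}$ to a harmonic function $v$ on $[0,\infty)^2\times\R$ with bounded Hessian, such that
\[
v_1=-\eps z_2\ \text{ on }\{z_1=0\},\qquad v_2=\eps z_1\ \text{ on }\{z_2=0\}.
\]
By reflection and Liouville's theorem, $v_y$ is an affine function of $y$ alone. So $v_{11}-v_{22}-2iv_{12}$ is a bounded holomorphic function of $z_1+iz_2$. Its imaginary part takes different constant values on the two sides of the quadrant. This forces it to be a nonzero multiple of $\log(z_1+iz_2)$ plus a constant, which is unbounded.
\end{example}

\begin{thebibliography}{99}

\bibitem{AB} R. Atar and K. Burdzy, \emph{On Neumann eigenfunctions in lip domains}, J. Amer. Math. Soc. 17 (2004).

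\bibitem{CC} L. Caffarelli and X. Cabr\'e, \emph{Fully nonlinear elliptic equations}, Amer. Math. Soc. Colloq. Publ. 43, 1995.

\bibitem{CIL} M. Crandall, H. Ishii and P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. 27 (1992).

\bibitem{Da} M. Dauge, \emph{Elliptic boundary value problems on corner domains}, Lecture Notes in Math. 1341, Springer, 1988.

\bibitem{DS} D. De Silva and O. Savin, \emph{A short proof of boundary Harnack principle}, J. Differential Equations 269 (2020).

\bibitem{DI} P. Dupuis and H. Ishii, \emph{On oblique derivative problems for fully nonlinear second-order elliptic PDE's on domains with corners}, Hokkaido Math. J. 20 (1991).

\bibitem{EL} N. Edelen and C. Li, \emph{Sharp Neumann eigenvalue estimates and $C^2$ elliptic regularity in non-obtuse polyhedral domains}, arXiv:2608.17194.

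\bibitem{Gr} M. Gromov, \emph{Dirac and Plateau billiards in domains with corners}, Cent. Eur. J. Math. 12 (2014).

\bibitem{HR} J. M. Harrison and M. Reiman, \emph{Reflected Brownian motion on an orthant}, Ann. Probab. 9 (1981).

\bibitem{KW} O. Kella and W. Whitt, \emph{Stability and structural properties of stochastic storage networks}, J. Appl. Probab. 33 (1996).

\bibitem{Ko} V. A. Kondrat'ev, \emph{Boundary value problems for elliptic equations in domains with conical or angular points}, Trudy Moskov. Mat. Obshch. 16 (1967).

\bibitem{Kr} N. V. Krylov, \emph{Boundedly inhomogeneous elliptic and parabolic equations in a domain}, Izv. Akad. Nauk SSSR Ser. Mat. 47 (1983).

\bibitem{Li} C. Li, \emph{The dihedral rigidity conjecture for $n$-prisms}, arXiv:1907.03855.

\bibitem{LZ} D. Li and K. Zhang, \emph{Regularity for fully nonlinear elliptic equations with oblique boundary conditions}, Arch. Ration. Mech. Anal. 228 (2018).

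\bibitem{Lb1} G. Lieberman, \emph{H\"older continuity of the gradient at a corner for the capillary problem and related results}, Pacific J. Math. 133 (1988).

\bibitem{Lb2} G. Lieberman, \emph{Higher regularity for nonlinear oblique derivative problems in Lipschitz domains}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 1 (2002).

\bibitem{LT} G. Lieberman and N. Trudinger, \emph{Nonlinear oblique boundary value problems for nonlinear elliptic equations}, Trans. Amer. Math. Soc. 295 (1986).

\bibitem{MR} V. Maz'ya and J. Rossmann, \emph{Elliptic equations in polyhedral domains}, Math. Surveys Monogr. 162, Amer. Math. Soc., 2010.

\bibitem{MS} E. Milakis and L. Silvestre, \emph{Regularity for fully nonlinear elliptic equations with Neumann boundary data}, Comm. Partial Differential Equations 31 (2006).

\bibitem{NV} N. Nadirashvili and S. Vl\u{a}du\c{t}, \emph{Singular viscosity solutions to fully nonlinear elliptic equations}, J. Math. Pures Appl. 89 (2008).

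\bibitem{SS} L. Silvestre and B. Sirakov, \emph{Boundary regularity for viscosity solutions of fully nonlinear elliptic equations}, Comm. Partial Differential Equations 39 (2014).

\bibitem{Tr} N. Trudinger, \emph{Comparison principles and pointwise estimates for viscosity solutions of nonlinear elliptic equations}, Rev. Mat. Iberoamericana 4 (1988).

\end{thebibliography}

\end{document}
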